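\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\ent}{\mathsf{e}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}

\begin{document}

\title[Typical points and expanding torus mappings]{Typical points and
measure rigidity for expanding torus mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_a$ be a one-parameter family of real analytic expanding mappings of a torus of any dimension, with totally irreducible linear part. We prove that a weak transversality condition makes a point $X(a)$ typical for the absolutely continuous invariant measure of $T_a$, for almost every $a$. For analytic families with pinched expansion, the condition is automatic unless $X$ is the continuation of a single point. The main step is a rigidity theorem: an ergodic measure whose unstable conditional measures are absolutely continuous along some analytic foliation is absolutely continuous. In particular, $u$-Gibbs measures of these mappings are unique.
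\end{abstract}

\maketitle

\section{Introduction}

Let $T_a$ be expanding mappings depending on a parameter $a$ in an interval $I$, and let $\mu_a$ be the absolutely continuous invariant probability measure of $T_a$. A point is \emph{typical} for $T_a$ if the averages of the Dirac masses along its orbit converge weakly to $\mu_a$. Almost every point is typical, but this says nothing about a point $X(a)$ that is chosen in advance. We ask whether such a point is typical for almost every $a$.

On the interval, this was proved by Schmeling \cite{schmeling} for $\beta$-transformations and by Bruin \cite{bruin} for tent mappings. Bj\"orklund and Schnellmann \cite{bs}, Schnellmann \cite{schnellmann,schnellmann2} and Persson \cite{persson} treated nonlinear families under a transversality condition, together with further assumptions. These proofs compare a small interval of parameters with an interval in the phase space.

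In dimension $d\geq2$ there is no such comparison. The points $T_a^n(X(a))$ fill only a curve, and the set of points that are not typical may contain curves. For linear mappings one can use Fourier series, and on homogeneous spaces one can use Ratner's theorems. For a nonlinear mapping, one has to classify the invariant measures that are made up of smooth measures on curves.

A special case is the uniqueness problem for the $u$-Gibbs measures of Pesin and Sinai \cite{ps} when the centre direction is expanded. It was raised for Anosov diffeomorphisms of $\T^3$ by Gogolev, Maimon and Kolmogorov \cite{gmk}. For dimension three, see \cite{katz,alos,epz} and the announcements reported in \cite{lxz}. In any dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{befr} obtain extra invariance of such measures from a quantitative non-integrability condition. The result closest to ours is that of Cantarino and Santiago \cite{cs}. For partially hyperbolic $C^2$ expanding mappings of $\T^2$, it says that an ergodic $u$-Gibbs measure of full support is absolutely continuous, provided that the strong unstable direction depends on the past. Using an announced minimality theorem, they remove the condition on the support when the eigenvalues are irrational.

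We prove a rigidity theorem for all real analytic expanding mappings of $\T^d$ with totally irreducible linear part. It needs no dominated splitting, no non-integrability, no condition on the support and no closeness to a linear mapping. We deduce from it that one parameter is enough for almost sure typicality in every dimension. Unlike the papers on interval mappings, we do not allow discontinuities, and we use analyticity in an essential way.

\section{Statement of the Results}

Let $I$ be a compact interval and $\T^d=\R^d/\Z^d$. We consider mappings $T_a\colon\T^d\to\T^d$ with the following properties.
\begin{itemize}
\item Each $T_a$ is real analytic, and $(a,x)\mapsto T_a(x)$ is $C^3$.
\item For some $1<\lambda\leq\Lambda$ and all $a$, $x$, $v$,
\[
\lambda|v|\leq|\dd T_a(x)v|\leq\Lambda|v|.
\]
\end{itemize}
Here $|\cdot|$ is the Euclidean norm. (A mapping that expands some other metric has an iterate of this kind.) The measure $\mu_a$ is unique and mixing, and it has a positive density \cite{ks}. Let $A$ be the integer matrix by which $T_a$ acts on the fundamental group.

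\begin{assumption}\label{ass:irr}
The matrix $A$ is totally irreducible: for every $q\geq1$, the characteristic polynomial of $A^q$ is irreducible over $\mathbb{Q}$.
\end{assumption}

If this fails, then a power of $A$ preserves a proper subtorus of positive dimension, and no point of that subtorus is typical for $A$.

Let $X\colon I\to\T^d$ be $C^3$, and put $\xi_j(a)=T_a^j(X(a))$.

\begin{assumption}\label{ass:trans}
There are $j_0$, $C$ and $\vartheta\geq1$, with $\log\vartheta\,\log\Lambda<(\log\lambda)^2$, such that
\[
0<\|\dd T_a^m(\xi_j(a))\|\,|\xi_j'(a)|\leq C\vartheta^m|\xi_{j+m}'(a)|
\]
for all $a\in I$, $j\geq j_0$ and $m\geq0$.
\end{assumption}

For $d=1$ and $\vartheta=1$ this is the usual transversality condition, compare Assumption~1 of \cite{persson}. We allow an exponential loss.

\begin{theorem}\label{the:typical}
Under Assumptions~\ref{ass:irr} and \ref{ass:trans}, the point $X(a)$ is typical for $T_a$ for Lebesgue almost every $a\in I$.
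\end{theorem}

Now consider a single mapping $T$ as above, with absolutely continuous invariant measure $\mu$. An invariant probability measure $\nu$ lifts to a measure on the backward orbits $(x_j)_{j\leq0}$. If $B$ is a small ball, then a backward orbit with $x_0\in B$ is described by $x_0$ and a sequence $\beta$ of inverse branches over $B$. The conditional laws $\nu_\beta$ of $x_0$ given $\beta$ are the unstable conditional measures of $\nu$. We call a measure \emph{absolutely continuous along} a foliation if its conditional measures on the plaques are absolutely continuous.

\begin{theorem}\label{the:rigid}
Let $T$ be a real analytic expanding mapping that satisfies Assumption~\ref{ass:irr}, and let $\nu$ be ergodic. Suppose that for some $B$ and a set of $\beta$ of positive measure, there are an open set $U_\beta$ with $\nu_\beta(U_\beta)>0$ and a real analytic foliation of $U_\beta$, of positive dimension, along which $\nu_\beta|_{U_\beta}$ is absolutely continuous. Then $\nu=\mu$.
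\end{theorem}

The foliations are not assumed to be invariant. If the derivative of $T$ has a dominated splitting $E^{uu}\oplus E^c$ over the space of backward orbits, then an invariant measure is called $u$-Gibbs if its lift is absolutely continuous along the foliation tangent to $E^{uu}$.

\begin{corollary}\label{cor:gibbs}
Let $T$ be as in Theorem~\ref{the:rigid}. For any dominated splitting with $E^{uu}\neq0$, the only $u$-Gibbs measure is $\mu$.
\end{corollary}

\section{Examples}

Assumption~\ref{ass:irr} is in force in this section. We call the family \emph{pinched} if
\[
\Lambda<\lambda^{(1+\sqrt5)/2}.
\]
This means that $\vartheta=\Lambda/\lambda$ is allowed in Assumption~\ref{ass:trans}. Pinched mappings can be far from linear. If $S$ is any analytic diffeomorphism homotopic to the identity and $A_0$ is totally irreducible, then $x\mapsto nA_0S(x)$ is pinched for all large integers $n$. For a constant family, Theorem~\ref{the:typical} gives the following.

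\begin{corollary}\label{cor:curves}
If $T$ is pinched, then almost every point of every immersed $C^3$ curve is typical for $T$.
\end{corollary}

Choose lifts $F_a\colon\R^d\to\R^d$, continuous in $a$. The conjugacy from $A$ to $F_a$ is $u\mapsto p_u(a)=\lim F_a^{-n}(A^nu)$, see \cite{shub}. We call the curves $a\mapsto p_u(a)$ \emph{continuations}. Along a continuation the symbolic orbit does not change, as for a fixed point that moves with $a$. This is the only obstruction in the pinched case.

\begin{corollary}\label{cor:analytic}
Suppose that the family is pinched and that $(a,x)\mapsto T_a(x)$ and $X$ are real analytic. If $X$ is not a continuation, then $X(a)$ is typical for almost every $a$.
\end{corollary}

\begin{proof}
For $a$ in a complex neighbourhood of $I$, the mapping $F_a^{-1}$ contracts a thin complex strip around $\R^d$ into itself. Hence the functions $p_u-u$ are holomorphic there and bounded uniformly in $u$. If $|p_u(a)-p_v(a)|\leq\Lambda^{-n}$ for one $a\in I$, then $|A^nu-A^nv|\leq C$, and so $|p_u-p_v|\leq C\lambda^{-n}$ on $I$. Put $\alpha=\log\lambda/\log\Lambda>1/2$.

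Lift $X$. For $a\in I$ let $f_a=X-p_u$, where $p_u(a)=X(a)$. This function has a zero of finite order at $a$. Suppose that the order has the same value $m\geq2$ for uncountably many $a$. Then there are such parameters $a_0$ and $a$, with $a_0$ fixed and $r=|a-a_0|>0$ arbitrarily small. Since $|f_a(a)-f_{a_0}(a)|\leq Cr^m$, we have $|f_a-f_{a_0}|\leq Cr^{m\alpha}$ on $I$. Take $1/2<\alpha'<\alpha$. The two-constants theorem and Cauchy's estimate give
\[
cr\leq|f_{a_0}^{(m-1)}(a)|=|(f_a-f_{a_0})^{(m-1)}(a)|\leq Cr^{m\alpha'},
\]
which is impossible for small $r$.

Thus $f_a'(a)\neq0$ outside a countable set. For such $a$, the vector $\xi_j'(a)=\dd T_a^j(X(a))f_a'(a)+O(1)$ tends to infinity. Since $|\xi_{j+1}'|\geq\lambda|\xi_j'|-C$, we get $|\xi_{j+m}'|\geq c\lambda^m|\xi_j'|$ on a neighbourhood of $a$, for all large $j$. So Assumption~\ref{ass:trans} holds there with $\vartheta=\Lambda/\lambda$.
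\end{proof}

We do not know whether Corollary~\ref{cor:analytic} holds without pinching. The next corollary needs none, and its condition involves only one iterate.

\begin{corollary}\label{cor:positive}
Suppose that all entries of the matrices $\dd T_a(x)$ are positive. There is a number $M$, depending only on the family, such that if all coordinates of some $\xi_{j_0}'$ exceed $M$ on $I$, then $X(a)$ is typical for almost every $a$.
\end{corollary}

\begin{proof}
If $v\geq0$, then every coordinate of $\dd T_av$ is at least $c|v|$. Hence $\xi_{j+1}'\geq(1-C/|\xi_j'|)\,\dd T_a\xi_j'$ coordinatewise, as long as $\xi_j'\geq0$. For large $M$ and $j>j_0$, it follows that $|\xi_j'|$ grows geometrically, that the coordinates of $\xi_j'$ are comparable, and that $\xi_{j+m}'\geq c\,\dd T_a^m\xi_j'$. This gives Assumption~\ref{ass:trans} with $\vartheta=1$.
\end{proof}

\section{Outline of the proof}

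We code orbits by digits. The whole past of a stationary sequence of digits carries only $o(N)$ information about the next $N$ digits. Hence two different pasts can be imposed on the same point at a negligible cost in entropy.

For Theorem~\ref{the:rigid}, take foliations of the largest possible dimension $k$. If those of two pasts were different, then the point would have almost full entropy along a foliation of dimension $k+1$, and magnification would turn this into absolute continuity. So the foliation does not depend on the past. It is then linear in the coordinates where $T$ is linear. A Diophantine argument identifies the transverse measure as Lebesgue measure, both for $\nu$ and for $\mu$.

For Theorem~\ref{the:typical}, an integration by parts in $a$ shows that the limit measures are invariant under a vector field, once the past and the direction of the curve are known. A second entropy argument shows that we can forget the direction.

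The plan of increasing the dimension of the leaves comes from \cite{em,befr}, but we use neither their drift argument nor normal forms. Lemma~\ref{lem:model} is in the spirit of the local entropy averages of \cite{hs}, and our use of the Kaimanovich--Vershik inequality follows \cite{hochman}. Lemma~\ref{lem:planes} rests on a separation argument of the kind used by Garsia \cite{garsia}, and is related to the entropy inequalities in \cite{el}. The use of leafwise measures as a factor is familiar from \cite{katokspatzier,el}. The second moment argument in Section~\ref{sec:switch} resembles that of \cite{ce}.

Section~\ref{sec:prep} contains the tools. Theorem~\ref{the:rigid} is proved in Section~\ref{sec:rigid}, and Theorem~\ref{the:typical} and Corollary~\ref{cor:gibbs} in Section~\ref{sec:typical}.

\section{Some preparations: On digits and entropy}\label{sec:prep}

\subsection{Digits and pasts}

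Fix $T$ as in Theorem~\ref{the:rigid} and any ergodic measure $\nu$. Let $F$ be a lift of $T$. By Shub \cite{shub}, $\|A^{-n}\|\to0$ and there is a homeomorphism $h$ of $\R^d$ that commutes with integer translations and satisfies $h\circ F=A\circ h$.

Identify $\T^d$ with a translate $D$ of $[0,1)^d$ such that $\log\dist(\cdot,\partial D)$ is $\nu$-integrable. Almost every translate will do. Let $(x_j)_{j\in\Z}$ be the stationary orbit with $x=x_0$ of law $\nu$. The \emph{digits} $b_j=F(x_j)-x_{j+1}\in\Z^d$ take finitely many values. The \emph{past} is $\omega=(b_j)_{j<0}$. An index $j$ on a random object denotes the same object at time $j$, so that $\omega_j=(b_i)_{i<j}$. We write $C_n$ both for the word $(b_0,\dots,b_{n-1})$ and for the set of points of $D$ with these first digits. Put
\[
G_b(z)=F^{-1}(z+b),\quad G^n=G_{b_0}\circ\dots\circ G_{b_{n-1}},\quad z_{-n}=G_{b_{-n}}\circ\dots\circ G_{b_{-1}}(z),
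\]
and $D_\omega=\{z:z_{-n}\in D\text{ for all }n\geq0\}$. Almost surely $\dist(x_j,\partial D)=e^{-o(|j|)}$. Therefore $x$ lies in the interior $D_\omega^\circ$, and
\begin{equation}\label{eq:cyl}
B(x,\Lambda^{-n}e^{-o(n)})\subset C_n,\qquad\diam C_n=O(\lambda^{-n}).
\end{equation}

Let $\nu_\omega$ be the law of $x$ given $\omega$. Further conditioning is shown by further indices. The past determines the branch $\beta$, and for a given branch the past is constant on $D_\omega$. So $\nu_\omega$ and $\nu_\beta$ are almost surely proportional near $x$. For a measure $\sigma$ on $\R^d$, let $\sigma^{(j)}$ be the image under $(G^j)^{-1}$ of the normalised restriction of $\sigma$ to $C_j$. Then $\nu_\omega^{(j)}=\nu_{\omega_j}$.

We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information. An \emph{extension} is an ergodic stationary process with $(x_j)$ as a factor. If $\mathscr M$ is a shift-invariant $\sigma$-algebra in an extension, for instance the trivial one, then
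\begin{equation}\label{eq:past}
\Inf(\omega;C_n\mid\mathscr M)=\Ent(C_n\mid\mathscr M)-n\Ent(b_0\mid\omega,\mathscr M)=o(n).
\end{equation}

Let $[u]_s$, or just $[u]$, be the dyadic cube of side about $e^{-s}$ that contains $u$. We use Fano's inequality and the following elementary facts.
\begin{itemize}
\item[(a)] If a bounded random vector $u\in\R^k$ has absolutely continuous conditional laws given $Z$, then $\Ent([u]_s\mid Z)=ks-o(s)$. If they are purely atomic, then this entropy is $o(s)$.
\item[(b)] If $|u-f(v)|\leq Le^{-s}$, where $L\geq1$ and $f$ is $L$-Lipschitz and determined by $Z$, then $\Ent([u]_s\mid[v]_s,Z)=O(1+\log L)$.
\item[(c)] If $u\in\R^k$ is bounded and $\Ent([u]_s\mid Z)\geq ks-o(s)$, then the same holds conditionally on any event that is determined by $Z$ and has probability bounded away from zero.
\end{itemize}

Fix $\Omega=\{z\in\mathbb C^d:|\operatorname{Re}z|<R,\ |\operatorname{Im}z|<\eta\}$, with $R$ large and $\eta$ small. The branches $G_b$ of the digits then map $\overline\Omega$ holomorphically into $\Omega$ and contract it by a factor $\lambda_1^{-1}$, where $\lambda_1>1$ is as close to $\lambda$ as we wish. Let $\mathscr H_p$ be the Hilbert space of square integrable holomorphic $p$-vector fields on $\Omega$ that are real at real points. Thus $\mathscr H_0$ consists of functions. By Montel's theorem, the pull-back $K_b$ by $G_b$ is a compact operator on $\mathscr H_p$. We write $K^j$ for the pull-back by $G^j$.

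Analytic germs and charts are coded by their Taylor coefficients. Events defined by the existence of such objects are therefore Suslin sets, and the objects can be chosen measurably by the Jankov--von Neumann theorem. We do this without further comment.

\subsection{Magnification}

In this subsection there is a probability space for each of infinitely many integers $N$. It carries the process $(x_j)$, a random variable $Z$ that determines $\omega$, and an event $E$ that is determined by $Z$ and has probability bounded away from zero. Let $\rho_j$ be the law of $x_j$ given $(Z,C_j)$, and let $\mathsf w$ be the Wasserstein distance. A measure $\sigma$ of mass at most one, determined by $Z$, is a \emph{model} for $x$ if
\[
\frac1N\sum_{j<N}\Exp\bigl(1_E\,\mathsf w(\rho_j,\sigma^{(j)})\bigr)\to0.
\]
If $\sigma(C_j)=0$, the distance is read as $\diam D$.

\begin{lemma}\label{lem:model}
\textup{(i)} If $\Inf(Z;C_N\mid\omega)=o(N)$, then $\nu_\omega$ is a model for $x$.

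\textup{(ii)} Let $s/N\to\gamma>\log\Lambda$ and $\Lambda^{-N}\leq r\leq1$. Suppose that on $E$ the variable $Z$ determines a ball $B\ni x$ of radius $r$ and a chart $(\tau,z)\colon2B\to\R^p\times\R^{d-p}$ with bi-Lipschitz constant $e^{o(N)}$. If
\[
\Ent([\tau(x)]_s\mid[z(x)]_s,Z,E)\geq p(s+\log r)-o(N),
\]
then $x$ has a model that is of the form $\dd\tau\otimes m(\dd z)$ on $2B$.
\end{lemma}

\begin{proof}
Let $\tilde x$ be a random point, and let $\tilde C_N$ be its word, or an extra symbol if $\tilde x\notin D$. Suppose that $\Prob(E,\tilde C_N\neq C_N)\to0$. Suppose also that the relative entropy of the law of $\tilde C_N$ given $Z$, with respect to $\sigma$, has integral $o(N)$ over $E$. We claim that $\sigma$ is a model.

Fix $l$. By the chain rule and Pinsker's inequality, the conditional laws of the $l$ digits that follow $\tilde C_j$, computed given $Z$ and computed from $\sigma$, are at total variation distance $o(1)$ on average over $j$ and $E$. Replacing $\tilde x$ by $x$ changes this average by $o(1)$. These $l$ digits determine $x_j$ up to $O(\lambda^{-l})$, and the claim follows.

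For (i), take $\tilde x=x$. For (ii), choose $\tilde x$ uniformly, in the chart, in the cube $[(\tau,z)(x)]_s$. By \eqref{eq:cyl}, $\Prob(E,\tilde C_N\neq C_N)\to0$. Let $m$ be the law of $z(\tilde x)$ given $Z$. Take its product with the uniform law on a cube of side $re^{o(N)}$ that contains $\tau(2B)$, and let $\sigma$ be the pull-back of this product to $2B$. The mean relative entropy of the law of $\tilde x$ with respect to $\sigma$ is $p(s+\log r)+o(N)$ minus the entropy in the hypothesis. It does not increase when we pass to words.
\end{proof}

Let $\mathscr J^r$ be the space of $r$-jets at $x$ of the analytic germs that vanish $\nu_\omega$-almost everywhere near $x$.

\begin{lemma}\label{lem:small}
Suppose that $\Inf(Z;C_N\mid\omega)=o(N)$. Let $g$ be a real analytic function determined by $Z$, which is holomorphic and uniformly bounded on a fixed complex neighbourhood of a closed ball $B$. Then for all $r$ and all $c,\varepsilon>0$,
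\[
\Prob\bigl(x\in B,\ |g(x)|\leq e^{-cN},\ \dist(j^r_xg,\mathscr J^r)\geq\varepsilon\bigr)\to0.
\]
\end{lemma}

\begin{proof}
Suppose not. Pass to a subsequence, call the event $E$, and add its indicator to $Z$. Let $\mathscr I_\omega\subset\mathscr H_0$ be the closed subspace of functions that vanish on the support of $\nu_\omega$. Then $K_{b_0}\mathscr I_\omega\subset\mathscr I_{\omega_1}$. On $E$ we have $K^jg\in\mathscr H_0$ for $j\geq j_0$, where $j_0$ is a constant. Put $a_j=\dist(K^jg,\mathscr I_{\omega_j})$. Then $a_{j_0}\leq C$ and $a_{j+1}\leq Ca_j$.

If $f\in\mathscr I_{\omega_j}$, then $f\circ(G^j)^{-1}$ vanishes $\nu_\omega$-almost everywhere on $C_j$, and its $r$-jet at $x$ differs from that of $g$ by at most $e^{Cj}\|K^jg-f\|$. Hence $a_j\geq e^{-Cj}$ on $E$.

Fix a small $c'>0$. For a large constant $L$, at least half of the $j\leq c'N$ satisfy $a_j\geq a_{j-1}/L$. For these $j$, the function $K^jg/a_j$ is congruent modulo $\mathscr I_{\omega_j}$ to a function $f_j$ in the image under $K_{b_{j-1}}$ of the ball of radius $L$. So $f_j$ lies in a fixed compact set $\mathscr K$, and we may take it to be determined by $(Z,C_j)$. Almost surely on $E$ we have $|f_j(x_j)|=|g(x)|/a_j\leq e^{-cN/2}$. Therefore
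\[
\int|f_j|\,\dd\nu_{\omega_j}\leq e^{-cN/2}+C\,\mathsf w(\rho_j,\nu_{\omega_j}).
\]
The left side is at least $\delta(\omega_j)$, where
\[
\delta(\omega)=\inf\Bigl\{\int|f|\,\dd\nu_\omega:f\in\mathscr K,\ \dist(f,\mathscr I_\omega)=1\Bigr\}>0.
\]
The law of $\delta(\omega_j)$ depends neither on $j$ nor on $N$. This contradicts Lemma~\ref{lem:model}(i).
\end{proof}

\subsection{Consequences of irreducibility}

\begin{lemma}\label{lem:dioph}
Let $W$ be a random proper subspace of $\R^d$ with the same law as $AW$. There is a number $\gamma$ such that almost surely
\[
c(W):=\inf_{b\in\Z^d\setminus\{0\}}|b|^\gamma\dist(b,W)>0.
\]
\end{lemma}

\begin{proof}
By averaging, the law of $W$ lifts to an invariant law on the pairs consisting of $W$ and a hyperplane that contains it. So we may assume that $W=\ker\ell$. The eigenvalues of $A$ are simple. Write $A=A_+R$ with commuting factors, where $A_+$ is diagonalisable with positive eigenvalues and $R$ generates a group with compact closure $\Gamma$. By Poincar\'e recurrence, $\ell$ is a left eigenvector of $A_+$. Hence the law of $W$ is $\Gamma$-invariant. The identity component $\Gamma_0$ is a torus, and it contains some power $R^q$.

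By Assumption~\ref{ass:irr}, the determinant of $b,A^qb,\dots,A^{q(d-1)}b$ is a non-zero integer. It follows that $\max_{S\in\Gamma_0}|\ell(Sb)|\geq c|\ell|\,|b|^{1-d}$. The functions $S\mapsto\ell(Sb)$ are trigonometric polynomials of bounded degree. Such a polynomial is smaller than $\varepsilon$ times its maximum only on a set of Haar measure $O(\varepsilon^\alpha)$, with a fixed $\alpha>0$. By the Borel--Cantelli lemma, $c(S^{-1}W)>0$ for almost every $S\in\Gamma_0$ if $\gamma$ is large.
\end{proof}

\begin{lemma}\label{lem:planes}
Let $\mathscr M$ be a shift-invariant $\sigma$-algebra in an extension. If the law of $h(x)$ given $(\omega,\mathscr M)$ is almost surely non-atomic, then it almost surely vanishes on all affine hyperplanes.
\end{lemma}

\begin{proof}
Otherwise, let $m<d$ be the least dimension of an affine subspace that is charged with positive probability. The event that $h(x)$ lies in a charged subspace of dimension $m$ is forward invariant, so it has probability one. There are countably many such subspaces, and they meet in null sets. The direction $W$ of the one through $h(x)$ is thus well defined, and $W_1=AW$. Add $W$ to $\mathscr M$. This only splits each conditional law into countably many parts. So the laws remain non-atomic, and $\Ent(b_0\mid\omega,\mathscr M)>0$.

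Let $u$ be the projection of $h(x)$ to $W^\perp$. By (a), $\Ent([u]_s\mid\omega,\mathscr M)=o(s)$. The first $O(s)$ digits determine $h(x)$ up to $e^{-s}$. So \eqref{eq:past} gives $\Ent([u]_s\mid\mathscr M)=o(s)$.

Consider the integer vector
\[
q_n=F^n(x)-x_n=A^nh(x)-h(x_n),\qquad|q_n|\leq e^{Cn}.
\]
Given $W$, $[u]_s$ and $[u_n]_s$, it is known modulo $W_n$ up to an error $e^{Cn-s}$. Let $s$ be a large multiple of $n$. By Lemma~\ref{lem:dioph}, these data determine $q_n$ when $c(W_n)\geq e^{-n}$, and this has probability tending to one. Hence $\Ent(q_n\mid\mathscr M)=o(n)$. But $q_n$ determines $x$ up to $O(\lambda^{-n})$. By \eqref{eq:cyl} and Fano's inequality, $\Ent(C_{\lfloor cn\rfloor}\mid\mathscr M)=o(n)$ for small $c>0$. This contradicts $\Ent(b_0\mid\omega,\mathscr M)>0$.
\end{proof}

In the next lemma $l$ is $1$ or $2$. Mappings of $\R^d$ act on each factor of $(\R^d)^l$, and $\bar x=(x,\dots,x)$.

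\begin{lemma}\label{lem:shape}
Suppose that $\nu_\omega$ is almost surely non-atomic. For $\nu$-almost every $x$, let $Y(x)$ be a germ at $\bar x$ of an analytic submanifold of $(\R^d)^l$, measurable in $x$, with $G_{b_0}Y(x_1)=Y(x)$. Suppose that for almost every $\omega$ there are countably many submanifolds such that $Y(x)$ is a germ of one of them for $\nu_\omega$-almost every $x$. Then the germ $h(Y(x))-h(\bar x)$ is almost surely a function of $\omega$, and it is locally invariant under all small translations $\bar u$, $u\in\R^d$.
\end{lemma}

\begin{proof}
Put $U_r(x)=h^{-1}(B(h(\bar x),r))$. Let $r(x)$ be half the supremum of those $r\leq1$ for which $Y(x)$ extends to a connected closed analytic submanifold of $U_r(x)$. For $r=r(x)$ there is such an extension $\hat Y(x)$, and it is unique by the identity theorem. Put $S(x)=h(\hat Y(x))-h(\bar x)$.

Suppose that $T^nx=T^nx'$. For a suitable $b\in\Z^d$, the mapping
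\begin{equation}\label{eq:deck}
z\mapsto F^{-n}(F^n(z)+b)=h^{-1}(h(z)+A^{-n}b)
\end{equation}
takes $Y(x)$ to $Y(x')$. It is an analytic diffeomorphism of $\R^d$, and it is a translation in the coordinate $h$. So $(r,S)$ has the same value at $x$ and $x'$, and it is measurable with respect to the future tail of the digits. For a finite-valued stationary process, the future tail and the past tail coincide modulo null sets \cite{rs}. Hence $(r,S)$ is a function of $\omega$.

Fix $\omega$ and one of the countably many submanifolds. Let $V$ be the set of $x$ at which $Y(x)$ is a germ of this submanifold and $(r,S)$ has its almost sure value. Let $x\in V$ be in the support of $\nu_\omega|_V$. The component $S'$ of $0$ in $S\cap B(0,r/2)$ is a neighbourhood of $0$ in $S$. Take $x'\in V$ close to $x$ and put $v=h(x')-h(x)$. The manifolds $\hat Y(x)$ and $\hat Y(x')$ have the same germ at $\bar x'$. The set $h^{-1}(h(\bar x')+S')$ is a connected open part of $\hat Y(x')$ that contains $\bar x'$ and lies in $U_r(x)$. By the identity theorem it lies in $\hat Y(x)$. Thus $S'+\bar v\subset S$, and in the same way $S'-\bar v\subset S$.

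By Lemma~\ref{lem:planes}, there are bases of $\R^d$ that consist of arbitrarily short vectors $v$ of this kind. Steps $\pm v$ can therefore follow any short segment as closely as we like. Since $S$ is closed in $B(0,r)$, the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{the:rigid}}\label{sec:rigid}

Let $\nu$ be as in the theorem. The event $\nu_\omega(\{x\})>0$ is forward invariant and does not have full probability. So $\nu_\omega$ is almost surely non-atomic.

Let $\Prob_N$ be the law of two copies $(\omega,x)$ and $(\omega',x')$ that have the same word $C_N$ and are independent given this word. Under $\Prob_N$ we have, by \eqref{eq:past},
\begin{equation}\label{eq:two}
|x-x'|=O(\lambda^{-N}),\qquad\Inf(\omega';C_N\mid\omega)\leq\Inf(\omega';C_N)=o(N).
\end{equation}
Let $\Prob_\infty$ be the law of two copies that have $x=x'$ and are independent given $x$. By martingale convergence, $\Prob_N\to\Prob_\infty$ on every measurable rectangle. So if $f$ and $f'$ are measurable mappings to Polish spaces, then the pair $(f(\omega,x),f'(\omega',x'))$ converges in law.

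\subsection{Analytic submanifolds}

\begin{proposition}\label{pro:manifolds}
Almost surely, $\nu_\omega$ vanishes on every analytic submanifold of dimension less than $d$.
\end{proposition}

\begin{proof}
Recall that the zero set of a non-zero analytic function on a connected manifold is a countable union of submanifolds of lower dimension. Suppose that $m<d$ is the least dimension of a submanifold that is charged with positive probability. By ergodicity, $\nu_\omega$ is almost surely carried by countably many $m$-dimensional submanifolds. We choose them measurably, as zero sets of submersions $g_{\omega,i}$ on balls. By the minimality of $m$, two $m$-dimensional submanifolds have the same germ at $\nu_\omega$-almost every common point. So the germ $Y(\omega,x)$ of the one through $x$ is well defined, and $G_{b_0}Y(\omega_1,x_1)=Y(\omega,x)$.

We claim that, $\Prob_\infty$-almost surely, if $g_{\omega',i}(x)=0$, then $g_{\omega',i}$ vanishes $\nu_\omega$-almost everywhere near $x$. By Krull's intersection theorem, an analytic germ belongs to an ideal if each of its jets is the jet of an element of the ideal. So if the claim fails, then for some $r$, some $\varepsilon>0$ and some component $g$ of $g_{\omega',i}$, we have $g(x)=0$ and $\dist(j_x^rg,\mathscr J^r)>\varepsilon$ with positive probability. We may also fix a complex domain and a bound for $g$. Then the event that $g(x')=0$ and $\dist(j_x^rg,\mathscr J^r)>\varepsilon$ has $\Prob_N$-probability bounded away from zero. By \eqref{eq:two}, this contradicts Lemma~\ref{lem:small} with $Z=(\omega,\omega')$.

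The claim and the minimality of $m$ give $Y(\omega,x)=Y(\omega',x)$ almost surely. Thus $Y$ depends only on $x$. By Lemma~\ref{lem:shape} with $l=1$, it has interior points in $\R^d$, which is impossible.
\end{proof}

\subsection{The foliation does not depend on the past}

Call an analytic chart $(t,y)$ on a ball, with values in $\R^k\times\R^{d-k}$, a \emph{$k$-chart for $\omega$} if $\nu_\omega$ is absolutely continuous there along the level sets of $y$. If $\Psi$ is a $k$-chart for $\omega$, then $\Psi\circ G_{b_0}$ is locally one for $\omega_1$. Let $k\geq1$ be the largest integer such that, with positive probability, $x$ lies in a $k$-chart for $\omega$. By ergodicity the probability is then one. If $k=d$, then $\nu$ is absolutely continuous and we are done. So let $k<d$.

\begin{proposition}\label{pro:same}
Let $\Psi_\omega$ and $\Psi'_\omega$ be two measurable choices of $k$-charts. Then $\Prob_\infty$-almost surely, if $x$ lies in the domains of $\Psi_\omega$ and $\Psi'_{\omega'}$, their foliations have the same germ at $x$.
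\end{proposition}

\begin{proof}
Suppose not. We shall produce $(k+1)$-charts.

\emph{Step 1: Coordinates.} Write $\Psi_\omega=(t,y)$ and $\Psi'_{\omega'}=(t',y')$. For one of the fields $\zeta=\partial/\partial t_i'$ and one of the components $u$ of $y=(u,w)$, the germ of $g=\zeta u$ at $x$ is non-zero with positive probability. This remains true on an event
\[
\{x\in B,\ \omega\in\mathscr E,\ \omega'\in\mathscr E'\},
\]
where $B$ is a fixed ball, and the charts of the pasts in $\mathscr E$ and $\mathscr E'$ are biholomorphic, with uniform bounds, on a fixed complex neighbourhood of $2B$.

From now on we work under $\Prob_N$. By Proposition~\ref{pro:manifolds}, $\mathscr J^r=0$ for all $r$. By Lemma~\ref{lem:small} and a diagonal argument, there are numbers $L=e^{o(N)}$, tending to infinity, such that the event above occurs together with $|g(x)|\geq1/L$ with probability bounded away from zero. Let $Q$ be the dyadic cube of side about $L^{-C_0}$ that contains $x$, where $C_0$ is a large constant. Put $Z=(\omega,\omega',Q)$, and note that $\Ent(Q)=o(N)$. Let $E$ be the event that $\omega\in\mathscr E$, $\omega'\in\mathscr E'$, and $Q\cap B$ contains a point $q$ with $|g(q)|\geq1/L$. We choose $q$ as a function of $Z$.

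Slide a point near $q$ along $\zeta$ to the hypersurface $u=u(q)$, and let $\tau$ and $z$ be the values of $t$ and $w$ there. At $q$ we have
\[
\dd\tau=\dd t-(\zeta t/g)\,\dd u,\qquad\dd z=\dd w-(\zeta w/g)\,\dd u.
\]
By Cauchy's estimates and the inverse function theorem, $(\tau,y)$ and $(\tau,u,z)$ are charts on a complex ball around $q$ of radius $L^{-O(1)}$, with bi-Lipschitz constants $L^{O(1)}$. Write $z=\Pi(\tau,y)$. The same is then true for
\[
\Phi_c=(t,u,\Pi(c,y)),
\]
for every constant $c$ within $L^{-O(1)}$ of $\tau(q)$. We take $C_0$ so large that $Q$ and $\tau(Q)$ are much smaller than these radii.

\emph{Step 2: Entropy along the leaves of $\Phi_c$.} Let $s=N\log\lambda$. Coordinates are evaluated at $x$ unless otherwise stated. Let $E_0\supset E$ be the event that $\omega\in\mathscr E$ and $Q$ meets $B$. By (a) and (c),
\begin{equation}\label{eq:full}
\Ent([t]\mid y,\omega,Q,E_0)\geq ks-o(N).
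\end{equation}
Write $\ent(v)=\Ent([v]\mid Z,E)$. The word $C_N$ determines $x$ up to $O(e^{-s})$. So by \eqref{eq:two}, conditioning on $\omega'$ as well costs only $o(N)$ in entropies at this scale. The same applies with the two copies exchanged. Thus, up to errors $o(N)$,
\[
\ent(x)=\ent(y)+ks=\ent(y')+ks.
\]
By (b), $\ent(\tau,y)=\ent(x)+o(N)$ and $\ent(\tau)\leq ks+o(N)$. Hence
\begin{equation}\label{eq:indep}
\Inf([\tau];[y]\mid Z,E)=o(N).
\end{equation}
The pair $(\tau,z)$ is constant along $\zeta$, so it is a function of $y'$ and of $k-1$ of the coordinates $t'$. Hence $\ent(\tau,z)\leq\ent(x)-s+o(N)$. Since $(\tau,u,z)$ is a chart,
\begin{equation}\label{eq:extra}
\Ent([u]\mid[\tau],[z],Z,E)\geq s-o(N).
\end{equation}

We now choose a new point $x^*$ on the same leaf. On $E_0$, draw it from the law of $x$ given $(\omega,Q,y)$, independently of everything else. Off $E_0$, put $x^*=x$. Then $(\omega,x^*)$ has the same law as $(\omega,x)$, and $y(x^*)=y$. Put $t^*=t(x^*)$. By \eqref{eq:full} and (c),
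\begin{equation}\label{eq:fresh}
\Ent([t^*]\mid x,Z,E)\geq ks-o(N).
\end{equation}
Let $Z^*=(Z,[\tau])$ on $E$, and $Z^*=Z$ elsewhere. Given $(\omega,C_N)$, the point $x^*$ is independent of $\omega'$. Hence $\Inf(Z;[x^*]\mid\omega)=o(N)$. Moreover, \eqref{eq:indep} and \eqref{eq:fresh} give $\Inf([\tau];[y],[t^*]\mid Z,E)=o(N)$. Therefore
\begin{equation}\label{eq:low}
\Inf(Z^*;[x^*]\mid\omega)=o(N).
\end{equation}

Let $c$ be the centre of $[\tau]$. The chart $\Phi_c$ is determined by $Z^*$. In it, $x^*$ has the coordinates $(t^*,u,z^*)$, where $|z^*-z|\leq e^{-s+o(N)}$. By \eqref{eq:extra} and \eqref{eq:fresh},
\begin{equation}\label{eq:sum}
\Ent([t^*],[u]\mid[z^*],Z^*,E)\geq(k+1)s-o(N).
\end{equation}

\emph{Step 3: Magnification.} In this step, digits and pasts are those of $(\omega,x^*)$. Let $n=\lfloor s/(2\log\Lambda)\rfloor$. By \eqref{eq:cyl}, \eqref{eq:low} and Fano's inequality, $\Inf(Z^*;C_n\mid\omega)=o(n)$. Both parts of Lemma~\ref{lem:model} apply, the second by \eqref{eq:sum}. They give a measure $\sigma$ that is of the form $\dd t\,\dd u\otimes m$ in the chart $\Phi_c$, on a ball around $Q$ of radius comparable to $\diam Q$, and such that
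\begin{equation}\label{eq:close}
\frac1n\sum_{j<n}\Exp\bigl(1_E\,\mathsf w(\nu_{\omega_j},\sigma^{(j)})\bigr)\to0.
\end{equation}

Let $\Xi=\partial_{t_1}\wedge\dots\wedge\partial_{t_k}\wedge\partial_u$ in the chart $\Phi_c$. There is $j_0=o(n)$ such that for $j\geq j_0$, the set $G^j\Omega$ lies in the complex domain of the chart and $C_j$ lies in the ball. For these $j$, Stokes' theorem on the leaves gives
\begin{equation}\label{eq:closed}
\int\langle\dd\eta,K^j\Xi\rangle\,\dd\sigma^{(j)}=0
\end{equation}
for every smooth $k$-form $\eta$ with compact support in $D_{\omega_j}^\circ$.

The norms $a_j=\|K^j\Xi\|$ satisfy $a_{j_0}\leq e^{o(n)}$ and $a_{j+1}\leq Ca_j$. Also $a_n\geq e^{-o(n)}$, since $T$ expands. So $a_j\geq a_{j-1}/2$ for a fixed positive proportion of the $j<n$. For these $j$, the field $K^j\Xi/a_j$ lies in a fixed compact set $\mathscr K$ of unit vectors of $\mathscr H_{k+1}$. We may assume that all $\Theta\in\mathscr K$ are pointwise decomposable and involutive, since these are closed conditions. (The second says that $[\iota_\alpha\Theta,\iota_{\alpha'}\Theta]\wedge\Theta=0$ for all constant $k$-covectors $\alpha,\alpha'$.)

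Let $\eta_i$ be $k$-forms of $C^2$ norm at most one, such that the multiples of those supported in any rational ball are dense among the test forms on that ball. Put
\[
\delta(\omega)=\min_{\Theta\in\mathscr K}\ \sum_{i:\ \operatorname{supp}\eta_i\subset D_\omega^\circ}2^{-i}\Bigl|\int\langle\dd\eta_i,\Theta\rangle\,\dd\nu_\omega\Bigr|.
\]
For the $j$ above, \eqref{eq:closed} gives $\delta(\omega_j)\leq C\,\mathsf w(\nu_{\omega_j},\sigma^{(j)})$ on $E$. By \eqref{eq:close} and stationarity, $\delta(\omega)=0$ with positive probability.

For such $\omega$, take a minimising $\Theta$. By Proposition~\ref{pro:manifolds}, $\Theta(x)\neq0$ for $\nu_\omega$-almost every $x$. By Frobenius' theorem, $\Theta=f\,\partial_1\wedge\dots\wedge\partial_{k+1}$ in an analytic chart near $x$, with $f\neq0$. The vanishing of the integrals says that $\partial_i(f\nu_\omega)=0$ there for $i\leq k+1$. So this is a $(k+1)$-chart for $\omega$, which contradicts the choice of $k$.
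\end{proof}

\subsection{Linear foliations}

Choose measurably countably many $k$-charts that cover $\nu_\omega$-almost every point. Apply Proposition~\ref{pro:same} to these charts and to their images under one step of the dynamics. We find that the germ of the foliation at $x$ depends only on $x$ and is invariant. So Lemma~\ref{lem:shape} applies, with $l=2$, to the germ of $\{(z,z'):y(z)=y(z')\}$.

In the coordinate $h$, this closed equivalence relation is thus locally translation invariant. It is therefore given near $x$ by a closed local subgroup of $\R^d$, that is, by a subspace $W$. This subspace has dimension $k$ and is a function of $\omega$, and $W_1=AW$. Put
\[
\pi(z)=h(z)+W\in\R^d/W,
\]
and let $\mathscr F_W$ be the partition of $\R^d$ into the fibres of $\pi$. It is an analytic foliation near $x$. The mappings \eqref{eq:deck} are analytic and preserve $\mathscr F_W$, and $\bigcup_nA^{-n}\Z^d$ is dense. Hence $\mathscr F_W$ is an analytic foliation of all of $\R^d$, and $\nu_\omega$ is absolutely continuous along it. Let $\vol_u$ be the volume on the leaf $\pi^{-1}(u)$, and put
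\[
\mathfrak m_W=\int_{\R^d/W}\vol_u\,\dd u.
\]

The next lemma holds for any ergodic measure in place of $\nu$, as long as $\log\dist(\cdot,\partial D)$ is integrable.

\begin{lemma}\label{lem:transverse}
In an extension, let $W$ be a subspace of dimension $k$ with $W_1=AW$. Suppose that $\mathscr F_W$ is analytic and that $\nu_{\omega,W}$ is absolutely continuous along it. Then $\nu_{\omega,W}$ is almost surely equivalent to $\mathfrak m_W$ on $D_\omega^\circ$.
\end{lemma}

\begin{proof}
Let $L(W)$ be one plus the Lipschitz constant of the tangent field of $\mathscr F_W$. The increments of $\log L(W_j)$ are bounded, so $L(W_{-n})=e^{o(n)}$ by the ergodic theorem and recurrence. If $J_W$ is the Jacobian of $F$ along $\mathscr F_W$, then the product
\[
\varrho(z)=\prod_{n\geq1}\frac{J_{W_{-n}}(0_{-n})}{J_{W_{-n}}(z_{-n})}
\]
therefore converges to a positive continuous function on $\R^d$. The mapping $G_{b_0}^{-1}$ takes the measures $\varrho\vol_u$ to the corresponding measures at time one, up to a factor that does not depend on $u$.

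Let $\kappa$ be the law of $x$ given $(\omega,W,\pi(x))$, and let $\tilde\kappa$ be the normalised restriction of $\varrho\vol_{\pi(x)}$ to $D_\omega$. Then $\kappa\ll\tilde\kappa$, $\kappa^{(j)}=\kappa_j$ and $\tilde\kappa^{(j)}=\tilde\kappa_j$. By martingale convergence, $\|\kappa_j-\tilde\kappa_j\|\to0$ almost surely. This sequence is stationary, so $\kappa=\tilde\kappa$. Thus
\[
\nu_{\omega,W}=\int\varrho\vol_u\,m(\dd u)\quad\text{on }D_\omega^\circ,
\]
for a unique Radon measure $m$ on $\pi(D_\omega^\circ)$.

Carry $m_{-n}$ to time zero by the mappings $u\mapsto Au-b_j$, $-n\leq j<0$. The resulting measures extend each other up to constant factors. By recurrence, their domains exhaust $\R^d/W$. So $m$ extends to a Radon measure $M$ on $\R^d/W$ that is determined by $(\omega,W)$. Let $\tilde M$ be the translate of $M$ by $-\pi(x)$, taken up to a constant factor. Then $\tilde M_1=A_*\tilde M$. Hence $(W,\tilde M)$ generates a shift-invariant $\sigma$-algebra $\mathscr M$.

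Since $\tilde M$ is a function of $(\omega,W,\pi(x))$, the law of $x$ given $(\omega,\mathscr M)$ is non-atomic. On the other hand, $(\omega,\mathscr M)$ determines $\pi(x)$ modulo the closed group of translations that take $M$ to a multiple of itself. A proper closed subgroup of $\R^d/W$ lies in countably many hyperplanes. By Lemma~\ref{lem:planes} the group is all of $\R^d/W$, and so $M$ is equivalent to Lebesgue measure.
\end{proof}

The lemma gives $\nu_\omega\ll\mathfrak m_W$. Now apply it to $\mu$, extended by an independent copy of the process $(W_j)$. This extension is ergodic, since $\mu$ is mixing. By bounded distortion, $\mu_\omega$ is equivalent to Lebesgue measure near $x$, so it is absolutely continuous along every analytic foliation. We conclude that for almost every $W$, the measure $\mathfrak m_W$ is equivalent to Lebesgue measure on some non-empty open set. The mappings \eqref{eq:deck} preserve both measure classes, so the equivalence holds on $\R^d$. Thus $\nu_\omega$ is absolutely continuous, and $\nu=\mu$. This proves Theorem~\ref{the:rigid}.

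\section{Proof of Theorem~\ref{the:typical}}\label{sec:typical}

\subsection{Fast vector fields}

We keep the setting of Section~\ref{sec:prep}, with $1\leq\vartheta<\lambda_1<\lambda$. Note that Assumption~\ref{ass:trans} implies $\vartheta<\lambda$. Let $\dd F$ act on $p$-vectors, and let $\chi$ be its largest Lyapunov exponent for $\nu$. A $p$-vector $v$ at a real point of $\Omega$ has a backward orbit $(v_{-m})$ along $\omega$. We call $v$ \emph{fast} if $|v_{-m}|\leq\vartheta^me^{-\chi m+o(m)}$.

\begin{lemma}\label{lem:fields}
For almost every $\omega$ and every fast $v$, the limit
\[
e_v(z)=\lim_{m\to\infty}\dd F^m(z_{-m})\,v_{-m}
\]
exists uniformly on $\Omega$. These fields form a space $\mathscr V_\omega$. Evaluation at any real point maps $\mathscr V_\omega$ isomorphically onto the fast vectors at that point, and $K_{b_0}\mathscr V_\omega=\mathscr V_{\omega_1}$. If $p=1$, then the fields in $\mathscr V_\omega$ commute.
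\end{lemma}

\begin{proof}
We have $|z_{-l}-x_{-l}|=O(\lambda_1^{-l})$. Birkhoff's theorem, applied to $\log\|\dd F^q\|$ for a large $q$, therefore gives
\begin{equation}\label{eq:norm}
\|\dd F^{l-m}(z_{-l})\|\leq C_{\omega,\varepsilon}\,e^{\chi(l-m)+\varepsilon l},\qquad0\leq m\leq l,\ z\in\Omega.
\end{equation}
Also $|\dd F(z_{-l-1})v_{-l-1}-v_{-l}|\leq C\lambda_1^{-l}|v_{-l-1}|$. Summing over $l\geq m$, we see that the limit exists and that
\[
|e_v(z)_{-m}-v_{-m}|\leq Ce^{-(\chi+c)m}
\]
for some $c>0$. So $e_v(z)$ is fast for every real $z$, and by \eqref{eq:norm} it defines the same field as $v$. This proves the statement on evaluation. The equivariance is clear from the formula. For $p=1$, the approximating fields commute, since they are images of constant fields.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gibbs}]
The ergodic components of a $u$-Gibbs measure are $u$-Gibbs, so let $\nu$ be ergodic. Take $p=\dim E^{uu}$ and $\vartheta=1$, and let $v$ be a $p$-vector that spans $E^{uu}$ at $x$. It is fast. By domination, $e_v(z)$ spans $E^{uu}$ at $z$, for the same inverse branches. So the strong unstable foliation is analytic for almost every branch, and Theorem~\ref{the:rigid} applies.
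\end{proof}

From now on $p=1$. Near every point of $\overline D$ there is then an analytic chart in which all fields of $\mathscr V_\omega$ are constant. We call such a chart \emph{flat}. Evaluation at the origin lets us regard subspaces of $\mathscr V_\omega$ as points of a Grassmannian of $\R^d$, which we embed in a Euclidean space.

A \emph{$k$-state} is a stationary process $(x_j,P_j)$, not necessarily ergodic, where $x$ has law $\nu$ and $P\subset\mathscr V_\omega$ is a subspace of dimension $k$, such that $P_1=K_{b_0}P$ and
\begin{equation}\label{eq:state}
\int ef\,\dd\nu_{\omega,P}=0\qquad\text{for all }e\in P,\ f\in C_c^\infty(D_\omega^\circ).
\end{equation}
Here $ef$ is the derivative of $f$ along $e$. In flat charts, \eqref{eq:state} says that $\nu_{\omega,P}$ is locally invariant under translation along $P$.

\subsection{From the parameter space to the phase space}\label{sec:switch}

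\begin{lemma}\label{lem:limit}
Under Assumption~\ref{ass:trans}, the following holds for almost every $a$. Almost every ergodic component of every accumulation point of $\frac1n\sum_{j<n}\delta_{\xi_j(a)}$ has a $1$-state for $T_a$.
\end{lemma}

\begin{proof}
By Assumption~\ref{ass:trans}, $|\xi_j'|\geq c(\lambda/\vartheta)^j$. Since $|\xi_{j+1}'|\geq\lambda|\xi_j'|-C$, we may increase $j_0$ so that
\begin{equation}\label{eq:growth}
|\xi_n'|\geq c\lambda^{n-j}|\xi_j'|,\qquad n\geq j\geq j_0.
\end{equation}
We have $\xi_{j+1}''=\dd T_a\xi_j''+O(|\xi_j'|^2)$. By Assumption~\ref{ass:trans} and \eqref{eq:growth}, the error term from step $j$ contributes $O((\vartheta/\lambda)^{n-j}|\xi_n'|^2)$ to $\xi_n''$. Hence $|\xi_n''|\leq C|\xi_n'|^2$. In the same way, $|\xi_n'''|\leq C|\xi_n'|^3$.

Let $\phi(x,v)$ be smooth on $\T^d\times(\R^d\setminus\{0\})$ and positively homogeneous of degree $-1$ in $v$. Put $\psi_j=\frac{\dd}{\dd a}\phi(\xi_j,\xi_j')$. Then $|\psi_j|\leq C$ and $|\psi_j'|\leq C|\xi_j'|$, and $\psi_j$ has a primitive of size $O(1/|\xi_j'|)$. An integration by parts and \eqref{eq:growth} give
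\[
\Bigl|\int_I\psi_i\psi_j\,\dd a\Bigr|\leq C\lambda^{-|j-i|}.
\]
So the averages of $\psi_j(a)$ tend to zero for almost every $a$. Fix $a$ such that this holds for a countable $C^1$-dense set of $\phi$, and write $T=T_a$.

Consider the empirical distributions, over $j<n$, of the sequences
\[
\bigl(\xi_{j+i},\ \xi_{j+i}'/|\xi_j'|,\ \xi_{j+i}''/|\xi_j'|^2\bigr)_i.
\]
Any accumulation point in the lemma is the law of $x=x_0$ in a limit $(x_i,v_i,w_i)_{i\in\Z}$ of these distributions. The limit is stationary up to the scaling $(v,w)\mapsto(cv,c^2w)$. It satisfies $x_{i+1}=Tx_i$ and
\begin{gather}
v_{i+1}=\dd Tv_i,\qquad w_{i+1}=\dd Tw_i+\dd^2T(v_i,v_i),\notag\\
|w_i|\leq C|v_i|^2,\qquad\|\dd T^m(x_{-m})\|\,|v_{-m}|\leq C\vartheta^m,\label{eq:bounds}\\
\Exp\bigl(\partial_x\phi(x_i,v_i)\,v_i+\partial_v\phi(x_i,v_i)\,w_i\bigr)=0.\label{eq:div}
\end{gather}

Let $\phi$ be supported over a small ball. Pull it back by one inverse branch of $T^m$, and use \eqref{eq:div} with $i=-m$. This shows that \eqref{eq:div} with $i=0$ holds conditionally on the branch $\beta$. The branch determines the backward averages, and hence the ergodic component of $(x_i)$. We may therefore pass to an ergodic component $\nu$. Then \eqref{eq:div} with $i=0$ holds conditionally on $\omega$, for $\phi$ with compact support over $D_\omega^\circ$.

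By \eqref{eq:bounds}, $v_0$ is fast. Put $e=e_{v_0}$. By \eqref{eq:bounds} again, $\dd T^mw_{-m}\to0$, and so
\[
w_0=\lim\dd^2T^m(x_{-m})(v_{-m},v_{-m})=\dd e(x)v_0.
\]
For fixed $\omega$, the mapping $(x,e)\mapsto(x,e(x))$ embeds $D_\omega^\circ\times\mathscr V_\omega$ in the tangent bundle, and its derivative takes $(e(x),0)$ to $(v_0,w_0)$. Let $\hat e=e/\|e\|$. Choose $\phi$ to extend $f(x)\alpha(\hat e)/\|e\|$, where $\alpha$ is any smooth function. Then \eqref{eq:div} becomes $\Exp(\alpha(\hat e)\,\hat ef(x)\mid\omega)=0$. Hence $P=\R e$ is a $1$-state.
\end{proof}

\subsection{Forgetting the direction}

\begin{proposition}\label{pro:forget}
Suppose that $\log\vartheta\,\log\Lambda<(\log\lambda)^2$. If $P$ is a $k$-state with $k$ maximal, then $\nu_{\omega,P}=\nu_\omega$ almost surely.
\end{proposition}

This finishes the proof of Theorem~\ref{the:typical}. Indeed, for the ergodic components in Lemma~\ref{lem:limit}, the maximal $k$ is at least one. By the proposition, $\nu_\omega$ is absolutely continuous along the analytic foliation tangent to $P$. Theorem~\ref{the:rigid} gives $\nu=\mu_a$, so $\mu_a$ is the only accumulation point.

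\begin{proof}[Proof of Proposition~\ref{pro:forget}]
By stationarity, $\Inf(P;C_n\mid\omega)=n\Delta$, where $\Delta=\Inf(P;b_0\mid\omega)$. We suppose that $\Delta>0$ and construct a $(k+1)$-state. Choose $\vartheta<\vartheta_1<\vartheta_2$ and $c_1,c_2$ with
\[
\frac{\log\vartheta_2}{\log\lambda}<c_1<c_2<\frac{\log\lambda}{\log\Lambda}.
\]
Put $R_i=[P]_{n\log\vartheta_i}$ for $i=1,2$, and $r=\vartheta_2^{-n}$.

\emph{Step 1: Two nearby subspaces.} The Lyapunov exponents of the fast vectors lie in $[\chi-\log\vartheta,\chi]$. So the mapping that $K^j$ induces on the subspaces of $\mathscr V_\omega$ has Lipschitz constant at most $\vartheta^je^{o(j)}$ times a tight random factor. Therefore $(\omega,R_1,C_j)$ determines $P_j$ up to an error that tends to zero in probability, uniformly in $j\leq n$. Approximating $P_j$ by a finite partition with null boundaries, and using Fano's inequality, we get
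\[
\Ent(b_j\mid\omega,R_1,C_j)\leq\Ent(b_j\mid\omega_j,P_j)+o(1).
\]
Summing over $j$ gives
\begin{equation}\label{eq:common}
\Inf(P;C_n\mid\omega,R_1)=o(n).
\end{equation}
In particular $\Ent(R_1\mid\omega)\geq n\Delta-o(n)$. Thus $\Ent([P]_s\mid\omega)$ grows at least linearly in $s$, and so $\Ent(R_2\mid\omega,R_1)\geq cn$ for some $c>0$ and infinitely many $n$. We keep only these $n$. By \eqref{eq:common}, $\Ent(R_2\mid\omega,R_1,C_n)\geq cn-o(n)$.

Let $(x',P')$ be a conditionally independent copy of $(x,P)$ given $(\omega,R_1,C_n)$. By Fano's inequality, $\dist(P,P')\geq r$ with probability bounded away from zero. By \eqref{eq:common},
\begin{equation}\label{eq:pair}
\Inf(P';C_n\mid\omega,P)=\Inf(P;C_n\mid\omega,P')=o(n).
\end{equation}

\emph{Step 2: Entropy along a larger subspace.} Let $Q_0$ be the dyadic cube of a fixed small size that contains $x$, and put $Z_0=(\omega,P,P',Q_0)$. Let $E$ be the event that $\dist(P,P')\geq r$ and that there is a flat chart on $10Q_0$ such that both the chart and the identification of $\mathscr V_\omega$ with a space of constant fields have distortion at most a fixed large constant. For suitable constants, $\Prob(E)$ is bounded away from zero. We work in this chart, where $P$ and $P'$ are subspaces of $\R^d$. Take a unit vector $v\in P'$ with $\dist(v,P)\geq cr$, and put $P^+=P+\R v$.

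Let $s=n\log\lambda$ and $\ent(\cdot)=\Ent([\cdot]_s\mid Z_0,E)$. We have $|x-x'|=O(e^{-s})$. By \eqref{eq:state}, \eqref{eq:pair}, (a) and (c), up to errors $o(n)$,
\[
\ent(x)=\ent(x\bmod P)+ks=\ent(x\bmod P')+ks.
\]
Given $Z_0$, let $U$, $U'$ and $V$ be independent of each other and of $x$. Let $U$ be uniform on the unit ball of $P$, let $U'$ be uniform on $[-v,v]$, and let $V$ be uniform on the ball of radius $r$ in $P^+$. By the last display, both $\ent(x+U)$ and $\ent(x+U')$ are at most $\ent(x)+o(n)$.

The inequality of Kaimanovich and Vershik \cite{kv}, after rounding to a lattice, says that independent vectors satisfy
\[
\ent(Y_0+Y_1+Y_2)+\ent(Y_0)\leq\ent(Y_0+Y_1)+\ent(Y_0+Y_2)+O(1).
\]
With $Y_0=x$ it gives $\ent(x+U+U')\leq\ent(x)+o(n)$. The vector $U+U'$ is uniform on a symmetric convex body in $P^+$ that contains a ball of radius $cr$. Hence $\ent(U+U'+V)\leq\ent(U+U')+O(1)$. A second application, with $Y_0=U+U'$, gives
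\[
\ent(x+V)\leq\ent(x+V+U+U')+O(1)\leq\ent(x)+o(n).
\]
Let $Q$ be the dyadic cube of side about $r$ that contains $x$. Up to errors $O(1)$, we have $\ent(x)=\Ent(Q\mid Z_0,E)+\ent(x\mid Q)$ and
\[
\ent(x+V)\geq\Ent(Q\mid Z_0,E)+\ent(x\bmod P^+\mid Q)+(k+1)(s+\log r).
\]
Put $Z=(Z_0,Q)$, and let $\tau$ and $z$ be orthogonal coordinates along $P^+$ and its complement. We have shown that
\[
\Ent([\tau]\mid[z],Z,E)\geq(k+1)(s+\log r)-o(n).
\]

\emph{Step 3: Magnification.} Apply Lemma~\ref{lem:model}(ii) with $N=\lfloor c_2n\rfloor$. We get a model $\sigma$ that is invariant under the fields of $P^+$ within distance $cr$ of $x$. For $j\geq c_1n$ we have $\diam C_j=o(r)$. So $\sigma^{(j)}$ is invariant in $D_{\omega_j}^\circ$ under the fields of $P_j^+=K^jP^+$. Note that $(\omega_j,P_j^+)$ is determined by $(Z,C_j)$.

Condition on $E$, choose $j$ uniformly between $c_1n$ and $N$, and take a limit in law of $(b_{j+i},P_{j+i}^+)_i$. The limit is stationary. The laws of the digit sequences have densities at most $1/\Prob(E)$ with respect to the original ergodic law. So in the limit the digits have that law. By the same bound and Lusin's theorem, expectations converge for all bounded functions that are measurable in the digits and continuous in the subspaces. In particular, the relations $P^+\subset\mathscr V_\omega$ and $P_1^+=K_{b_0}P^+$ hold in the limit.

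Finally, fix a test function $f$. Let $e=e(\omega,P^+)\in P^+$ be bounded in $\mathscr H_1$, measurable in $\omega$, continuous in $P^+$, and zero unless $\operatorname{supp}f\subset D_\omega^\circ$. Before the limit, the expectation of $e_jf(x_j)$ given $(Z,C_j)$ is $O(\mathsf w(\rho_j,\sigma^{(j)}))$ on $E$. Since $\sigma$ is a model, $\Exp(ef(x))=0$ in the limit. As $e$ and $f$ are arbitrary, \eqref{eq:state} holds for $P^+$. So $P^+$ is a $(k+1)$-state, which contradicts the choice of $k$.
\end{proof}

\end{document}
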